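\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\p}{\mathbb P}
\newcommand{\e}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cI}{\mathcal I}
\newcommand{\sE}{\mathscr E}
\newcommand{\sD}{\mathscr D}
\newcommand{\sM}{\mathscr M}
\newcommand{\one}{\mathbf 1}
\newcommand{\off}{\text{ off }}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\Aut}{\operatorname{Aut}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]

\title{\bf The incipient infinite cluster exists in every dimension}
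\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Kesten's incipient infinite cluster for Bernoulli bond percolation on $\Z^d$ for every $d\geq2$: critical percolation conditioned to connect the origin to the boundary of $[-n,n]^d$ converges as $n\to\infty$. The same limit is obtained by conditioning on the volume of the cluster, and by approaching $p_c$ from above or from below. The last three constructions work on every unimodular transitive graph with $p_c<1$, and the limit depends continuously on the graph. The proof rests on a new four-point inequality that holds on every graph.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be a connected, locally finite graph with a root vertex $o$. \textbf{Bernoulli bond percolation} is the product measure $\p_p$ on $\{0,1\}^E$ under which each edge is \textbf{open} with probability $p$ and \textbf{closed} otherwise. We write $K_x$ for the \textbf{cluster} of $x$, meaning its component in the graph of open edges, and $p_c$ for the \textbf{critical probability} above which infinite clusters appear. Convergence of measures on $\{0,1\}^E$ will always mean convergence on \textbf{cylinder events}, those that depend on finitely many edges.

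It is now known that a transitive graph with $p_c<1$ has no infinite cluster at $p_c$. Critical clusters nevertheless have infinite expected size, and the next question is what a very large one looks like. The object that is supposed to answer this question is the \textbf{incipient infinite cluster} (IIC). In 1986, Kesten \cite{Kes86} proposed to define it either by conditioning the critical cluster of the origin to reach a distant boundary, or by conditioning the cluster to be infinite and letting $p\downarrow p_c$. He proved that in the plane both limits exist and agree. Subsequential limits exist in any dimension by compactness. The difficulty is to show that there is only one, that is, that the cluster forgets how it was forced to be large. To our knowledge this was open on $\Z^d$ for $3\leq d\leq10$.

Our main result settles the problem in all dimensions.

\begin{thm}\label{thm:Zd}
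For every $d\geq2$ there is a probability measure $\nu$ on bond configurations of $\Z^d$ such that
\begin{align*}
\nu&=\lim_{n\to\infty}\p_{p_c}\bigl(\,\cdot\mid o\lr\partial[-n,n]^d\bigr)
=\lim_{p\downarrow p_c}\p_p(\,\cdot\mid o\lr\infty)
=\lim_{p\uparrow p_c}\frac{\e_p[\,|K_o|\,;\,\cdot\,]}{\e_p|K_o|}\\
&=\lim_{n\to\infty}\p_{p_c}(\,\cdot\mid |K_o|\geq n)
=\lim_{n\to\infty}\p_{p_c}(\,\cdot\mid |K_o|=n).
\end{align*}
Under $\nu$, the cluster of the origin is the only infinite cluster and has one end.
\end{thm}

The proof uses almost no Euclidean geometry, and most of the theorem holds on any unimodular transitive graph. Throughout, transitive graphs are infinite, connected, simple and locally finite. A closed transitive group $\Gamma\subseteq\Aut(G)$ is \textbf{unimodular} if it obeys the \textbf{mass-transport principle}: $\sum_xf(o,x)=\sum_xf(x,o)$ whenever $f\geq0$ is invariant under the diagonal action of $\Gamma$. The graph is unimodular if $\Aut(G)$ is. Cayley graphs and amenable transitive graphs are unimodular \cite[Chapter 8]{LP16}. We write $\mathscr G_h$ for a \textbf{ghost field}, a random set that contains each vertex with probability $h$, independently of the other vertices and of the percolation.

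\begin{thm}\label{thm:transitive}
Let $G$ be a unimodular transitive graph with $p_c<1$. There is a probability measure $\nu_G$, under which $K_o$ is the only infinite cluster and has one end, such that the following hold.
\begin{enumerate}
\item $\p_p(\,\cdot\mid o\lr\mathscr G_h)\to\nu_G$ as $(p,h)\to(p_c,0)$ with $h>0$.
\item $\p_p(\,\cdot\mid o\lr\infty)\to\nu_G$ as $p\downarrow p_c$, and $\e_p[\,|K_o|\,;\,\cdot\,]/\e_p|K_o|\to\nu_G$ as $p\uparrow p_c$.
\item Let $p_n\to p_c$ and $k_n\to\infty$, and let $\mathcal A_n$ be an automorphism-invariant family of finite connected subgraphs with at least $k_n$ vertices each. If $\p_{p_n}(K_o\in\mathcal A_n)=e^{-o(k_n)}$, then $\p_{p_n}(\,\cdot\mid K_o\in\mathcal A_n)\to\nu_G$. In particular, $\p_{p_c}(\,\cdot\mid|K_o|\geq n)\to\nu_G$.
\end{enumerate}
\end{thm}

Item 3 says that no constraint on the global shape of a critical cluster can change its appearance around a typical point, unless that constraint is exponentially unlikely.

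A sequence of transitive graphs $G_n$ \textbf{converges locally} to $G$ if, for each $r$, the ball of radius $r$ in $G_n$ is eventually isomorphic to the corresponding rooted ball in $G$. Easo and Hutchcroft \cite{EH23} proved Schramm's conjecture that $p_c(G_n)\to p_c(G)$ in this case, provided that $p_c(G_n)<1$ for all $n$. We show that the IIC is local too.

\begin{thm}\label{thm:local}
Let $G$ and $(G_n)_{n\geq1}$ be unimodular transitive graphs with critical probability less than $1$. If $G_n\to G$ locally then $\nu_{G_n}\to\nu_G$, for any choice of identifications between rooted balls of divergent radius.
\end{thm}

\subsection{Previous work}

\noindent\textbf{Two dimensions.} Kesten \cite{Kes86} used open circuits in annuli to separate the neighbourhood of the origin from the distant conditioning. J\'arai \cite{Jar03} showed that several other natural constructions yield the same measure. Basu and Sapozhnikov \cite{BS17} extended Kesten's theorem to graphs that have a unique infinite cluster in the supercritical phase and satisfy a quasi-multiplicativity hypothesis for annulus crossings. They verified this hypothesis for slabs. It is not known in $\Z^3$, and is expected to fail above six dimensions.

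\medskip
\noindent\textbf{High dimensions.} Van der Hofstad and J\'arai \cite{HJ04} constructed the IIC by the lace expansion, conditioning on a connection to a distant point or letting $p\uparrow p_c$. Their results were extended by Heydenreich, van der Hofstad and Hulshof \cite{HHH14}, and to very general conditionings by Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS25}. These works need mean-field estimates, which for the nearest-neighbour model are available when $d\geq11$ \cite{FH17}.

\medskip
\noindent\textbf{No percolation at criticality.} Kozma and Nitzan \cite{KN24} reduced the absence of infinite critical clusters in $\Z^d$ to a correlation inequality. The required inequality was proved in 2026 \cite{Led26}; see the accounts in \cite{Bla26,Gou26}. The general quasi-transitive case was proved in \cite{OAI26}. We use this theorem as an input. We also adapt a lemma from \cite{OAI26}, as explained below.

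\medskip
\noindent\textbf{The intermediate dimensions.} The planar and high-dimensional constructions work for opposite reasons. In the plane two large clusters cannot avoid each other, and their forced meetings erase information. In high dimensions they barely interact, so that the backbone behaves like a random walk. For $3\leq d\leq10$ the estimates needed to run either argument are not available. Our proof never determines which situation holds.

\subsection{About the proof}

Every subsequential limit in Theorem~\ref{thm:Zd} is the restriction to $\{o\lr\infty\}$ of a $\sigma$-finite measure under which there is an infinite cluster, and which is unchanged when an edge is resampled with parameter $p_c$. We call such measures \emph{incipient}. We prove that there is only one invariant incipient measure up to a scalar. If there were two, the positive and negative parts of their difference would be mutually singular incipient measures $\mu_+$ and $\mu_-$. We rule this out in two steps.

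\medskip
\noindent\textbf{Singularity implies avoidance.} Writing $\tau_{xy}=\p_p(x\lr y)$, we prove that
\begin{equation}\label{eq:intro4}
\p_p(y\lr a,\ z\lr b,\ y\nlr z)\ \geq\ \tau_{ya}\tau_{zb}-2\sqrt{\tau_{ya}\tau_{zb}\tau_{yb}\tau_{za}}
\end{equation}
for any four vertices of any finite graph. The BK inequality bounds the left side above by $\tau_{ya}\tau_{zb}$. Thus two connections can seriously obstruct each other only if exchanging their targets costs at most a constant factor. We prove the inequality with incipient measures in place of the targets $a$ and $b$. When the measures are singular the exchange can be made arbitrarily costly, so an infinite $\mu_+$-path can avoid an infinite $\mu_-$-cluster.

Taking $a=y$ in \eqref{eq:intro4} gives a three-point inequality of the form discovered by Gladkov \cite{Gla24}. The proof of \eqref{eq:intro4} compares an exploration in the whole graph with one in the complement of a cluster, an idea that goes back to Aizenman, Kesten and Newman \cite{AKN87}. Its main estimate, Lemma~\ref{lem:second}, adapts the second-moment bound for weighted pivotal edges in \cite[Section 3.3]{OAI26}, from which we take the use of martingales conditioned on avoidance. In that paper the weights and the pivotal edges refer to the same connection and the bound is an absolute constant. Here they refer to different connections, and the bound has to scale with the connection probabilities.

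\medskip
\noindent\textbf{Avoidance contradicts singularity.} By mass transport, if an infinite $\mu_+$-path can leave the boundary of a $\mu_-$-cluster somewhere, then it can do so at a positive proportion of the vertices. A large finite piece of a $\mu_-$-cluster then has so many $\mu_+$-continuations that its weight under $\mu_+$ is at least a constant times its weight under $\mu_-$. This is impossible for singular measures.

\medskip
Conditioning to reach the boundary of a box is not translation invariant. To handle it we prove the uniqueness statement for all incipient measures that are comparable with each of their translates. This covers connections to a distant half-space, and the exterior of a box is a union of $2d$ half-spaces.

\subsection{Organization and overview}

\noindent\textbf{Section \ref{sec:incipient}:} We list the results we rely on, define incipient measures, and extend the standard correlation inequalities to them.

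\smallskip
\noindent\textbf{Section \ref{sec:step}:} We state the uniqueness result, Proposition~\ref{prop:unique}, and deduce the three theorems from it.

\smallskip
\noindent\textbf{Section \ref{sec:four}:} We prove the four-point inequality. No symmetry is used here.

\smallskip
\noindent\textbf{Section \ref{sec:proof}:} We prove Proposition~\ref{prop:unique}.

\smallskip
\noindent\textbf{Section \ref{sec:closing}:} We describe what the method leaves open.

\section{Incipient measures and their correlation inequalities}\label{sec:incipient}

\subsection{Background}

Besides the Harris and BK inequalities \cite[Chapter 2]{Gri99}, our main inputs are the following.

\begin{thm}\label{thm:inputs}
Let $G$ be a transitive graph with $p_c<1$.
\begin{enumerate}
\item \textup{\cite[Theorem 1.1]{OAI26}} We have $\p_{p_c}(o\lr\infty)=0$.
\item \textup{\cite{AN84,AB87,DT16}} We have $\e_p|K_o|<\infty$ if and only if $p<p_c$.
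\end{enumerate}
\end{thm}

\begin{thm}[van den Berg, H\"aggstr\"om and Kahn \cite{BHK06}]\label{thm:BHK}
Let $y$ and $w$ be distinct vertices of a finite graph. Under $\p_p(\,\cdot\mid y\nlr w)$, any two increasing functions of $K_y$ have non-negative covariance.
\end{thm}

By exhaustion, Theorem~\ref{thm:BHK} also holds for bounded functions on an infinite graph whose clusters are almost surely finite.

\subsection{Incipient measures}\label{subsec:def}

In this subsection and in Section~\ref{sec:four}, $(V,E)$ is any countable, locally finite graph, possibly with loops and multiple edges. We fix $p\in(0,1)$, put $q=1-p$, and assume that $\p=\p_p$ has no infinite clusters almost surely. For $D\subseteq V$, we write $\partial D$ for the set of edges with exactly one endpoint in $D$. An edge \textbf{touches} $D$ if it has at least one endpoint in $D$, and a connection holds \textbf{off} $D$ if it is realized by an open path with no vertex in $D$.

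\begin{defn}
A measure $\mu$ on $\{0,1\}^E$ is \textbf{incipient} if it has the following properties.
\begin{itemize}
\item[(I1)] Almost every configuration has an infinite cluster.
\item[(I2)] $\mu(x\lr\infty)<\infty$ for every vertex $x$.
\item[(I3)] $q\,\mu(\sE\cap\{e\text{ open}\})=p\,\mu(\sE\cap\{e\text{ closed}\})$ for every edge $e$ and every event $\sE$ that does not depend on $e$.
\end{itemize}
The zero measure is allowed. We write $u_\mu(x)=\mu(x\lr\infty)$ and $u_\mu(x;D)=\mu(x\lr\infty\off D)$.
\end{defn}

A \textbf{partial configuration} $\xi$ assigns states to a finite set of edges. We identify $\xi$ with the corresponding cylinder event, and write $\omega^\xi$ for the configuration $\omega$ overwritten by $\xi$. Iterating (I3) gives
\begin{equation}\label{eq:product}
\mu(\sE\cap\xi)=\p(\xi)\mu(\sE)\qquad\text{if $\sE$ does not depend on the edges of $\xi$.}
\end{equation}
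For a general event $\sE$ we define
\[
\mu(\sE\mid\xi):=\frac{\mu(\sE\cap\xi)}{\p(\xi)}=\mu(\{\omega:\omega^\xi\in\sE\}).
\]
Note that the denominator is $\p(\xi)$. The measure $\mu(\,\cdot\mid\xi)$ is incipient on the graph obtained by contracting the open edges of $\xi$ and deleting its closed edges. Every general statement about $\p$ and $\mu$ therefore applies to $\p(\,\cdot\mid\xi)$ and $\mu(\,\cdot\mid\xi)$ as well.

If $\sE$ is increasing and $\mu(\sE)<\infty$, then $\mu(\sE\mid\xi)$ is an increasing function of $\xi$. Harris' inequality thus gives
\begin{equation}\label{eq:Harris}
\int_{\sE}f\,d\mu\ \geq\ \e[f]\,\mu(\sE)
\end{equation}
for every increasing function $f$ of finitely many edges. By monotone convergence we may also take $f=\one(x\lr y\off D)$. One consequence is that
\begin{equation}\label{eq:neighbour}
u_\mu(x';D)\geq p\,u_\mu(x;D)\qquad\text{whenever $x'\notin D$ is a neighbour of $x$.}
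\end{equation}
In particular, on a connected graph, an incipient measure with $u_\mu(x)=0$ for some $x$ is zero.

\begin{lem}\label{lem:basic}
Let $\mu$ and $\mu'$ be incipient.
\begin{enumerate}
\item $\mu$-almost every configuration has exactly one infinite cluster $\cI$, and $\cI$ has one end.
\item Under the finite measure $\mu(\,\cdot\cap\{x\lr\infty\})$, conditionally on the subgraph $\cI$, the edges not touching $\cI$ are independently open with probability $p$.
\item The positive part $(\mu-\mu')^+$ is incipient.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda\subseteq B$ be finite sets of vertices, and fix the states of the edges not touching $B$. If two distinct infinite clusters meet $\Lambda$, then $\{\Lambda\lr\infty\}$ and $\{\Lambda\lr V\setminus B\}$ occur disjointly as increasing events in the remaining edges. By \eqref{eq:product} and the BK inequality, this has $\mu$-measure at most $\mu(\Lambda\lr\infty)\p(\Lambda\lr V\setminus B)$, which tends to $0$ as $B\uparrow V$. So the infinite cluster is unique. By \eqref{eq:product} it remains unique after any finite set of edges is closed, and hence has one end.

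For item 2, let $F$ be a finite set of edges. The event that no edge of $F$ touches $\cI$ does not depend on the states in $F$, and on this event neither does $\cI$. The claim follows from \eqref{eq:product}.

For item 3, let $\lambda=\mu+\mu'$ and $f=d\mu/d\lambda$, so that $(\mu-\mu')^+=(2f-1)^+\lambda$. Fix an edge $e$. The event $\{\Lambda\lr\infty\}$ does not depend on $e$ once $\Lambda$ contains its endpoints, so $\lambda$ is $\sigma$-finite on the $\sigma$-algebra generated by the other edges. By (I3), the density of $\mu$ with respect to $\lambda$ on that $\sigma$-algebra is a version of $f$. This version does not depend on $e$, so $(2f-1)^+\lambda$ satisfies (I3) at $e$. Properties (I1) and (I2) are inherited from $\lambda$.
\end{proof}

\begin{lem}\label{lem:BHK}
Let $y,w,v,z$ be vertices and let $\sD=\{y\nlr w\}$. Let $(m,*)$ be either $(\p,z)$ or $(\mu,\infty)$, where $\mu$ is incipient. Then
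\begin{align}
\p(\sD)\,m(\sD,\,w\lr v,\,w\lr *)&\geq\p(\sD,\,w\lr v)\,m(\sD,\,w\lr *),\label{eq:C1}\\
\p(\sD)\,m(\sD,\,y\lr v,\,w\lr *)&\leq\p(\sD,\,y\lr v)\,m(\sD,\,w\lr *).\label{eq:C2}
\end{align}
\end{lem}

\begin{proof}
The function $g(D)=m(w\lr *\off D)$ is bounded and decreasing. On $\sD\cap\{w\lr *\}$ the cluster $K_y$ is finite $m$-almost everywhere, and by \eqref{eq:product} we have $m(K_y=D,\,w\lr *)=\p(K_y=D)g(D)$ for every finite $D\not\ni w$. Applying Theorem~\ref{thm:BHK} to $-g(K_y)$ and $\one(v\in K_y)$ gives \eqref{eq:C2}. Next, let $g'(D)=\p(w\lr v\off D)$. Harris' inequality, in the form \eqref{eq:Harris} when $m=\mu$, gives
\[
m(K_y=D,\,w\lr v,\,w\lr *)\geq\p(K_y=D)g(D)g'(D).
\]
Since $g$ and $g'$ are both decreasing, Theorem~\ref{thm:BHK} gives \eqref{eq:C1}.
\end{proof}

\section{The uniqueness step}\label{sec:step}

In this section $G$ is a transitive graph with $p_c<1$, and incipient measures are taken with $p=p_c$. Theorem~\ref{thm:inputs} ensures that the assumptions of Section~\ref{subsec:def} hold.

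\subsection{Statement of the uniqueness step}

We write $\gamma\mu$ for the image of a measure $\mu$ under an automorphism $\gamma$.

\begin{prop}[Uniqueness]\label{prop:unique}
Let $\Gamma\subseteq\Aut(G)$ be a closed, transitive, unimodular group, and let $\mu_0$ be a $\Gamma$-invariant incipient measure with $\mu_0(o\lr\infty)=1$. Let $\mu$ be an incipient measure such that, for each $\gamma\in\Gamma$, either $\gamma\mu\leq\mu$ or $\gamma\mu\geq\mu$. Then $\mu=\mu(o\lr\infty)\,\mu_0$.
\end{prop}

\subsection{Subsequential limits}

Let $p_n\to p_c$, and let $G_n$ be rooted graphs whose balls of radius $r_n\to\infty$ are identified with those of $G$. Except in the proof of Theorem~\ref{thm:local} we will take $G_n=G$. Suppose that each cluster of $p_n$-percolation on $G_n$ is declared \textbf{marked} or unmarked by a rule that looks only at that cluster. The rule may be random, provided that it is independent of the percolation. We write $\p_n$ for the joint law, and $\sM(\Lambda)$ for the event that a marked cluster meets $\Lambda$.

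\begin{lem}\label{lem:limit}
Suppose that there are numbers $Z_n>0$ such that, for all $x\in V$ and $k\geq1$,
\begin{equation}\label{eq:escape}
\p_n(\sM(x))=O(Z_n)\qquad\text{and}\qquad\p_n(\sM(x),\,|K_x|\leq k)=o(Z_n).
\end{equation}
Then every subsequence has a further subsequence along which
\begin{equation}\label{eq:limit}
Z_n^{-1}\p_n\bigl(\,\cdot\cap\sM(\Lambda)\bigr)\to\mu\bigl(\,\cdot\cap\{\Lambda\lr\infty\}\bigr)\qquad\text{for every finite }\Lambda\subseteq V,
\end{equation}
where $\mu$ satisfies \textup{(I1)} and \textup{(I2)}. If the marked clusters are those meeting a (possibly random) set of vertices $A_n$, then $\mu$ is incipient.
\end{lem}

\begin{proof}
By compactness and a diagonal argument, we may assume that the left side of \eqref{eq:limit} converges to a finite measure $\lambda_\Lambda$ for every $\Lambda$. Let $\Lambda'\subseteq\Lambda$, and let $\mathscr L_k$ be the cylinder event that some cluster meeting $\Lambda'$ has more than $k$ vertices. By \eqref{eq:escape}, the event $\sM(\Lambda')\setminus\mathscr L_k$ has probability $o(Z_n)$. On $(\sM(\Lambda)\cap\mathscr L_k)\setminus\sM(\Lambda')$, some $x\in\Lambda$ lies in a marked cluster and some $x'\in\Lambda'$ lies in a different cluster with more than $k$ vertices. Conditioning on $K_x$ bounds the probability of this by
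\[
\sum_{x\in\Lambda}\sum_{x'\in\Lambda'}\p_n(\sM(x))\,\p_n(|K_{x'}|>k).
\]
Thus $|\lambda_{\Lambda'}(\sE)-\lambda_\Lambda(\sE\cap\mathscr L_k)|\leq C_\Lambda\p_{p_c}(|K_o|>k)$ for every cylinder event $\sE$. Letting $k\to\infty$ gives $\lambda_{\Lambda'}=\lambda_\Lambda(\,\cdot\cap\{\Lambda'\lr\infty\})$. The measures $\lambda_\Lambda$ therefore increase to a measure $\mu$ satisfying (I1), (I2) and \eqref{eq:limit}.

In the case of the last sentence of the lemma, $\sM(\Lambda)=\{\Lambda\lr A_n\}$ does not depend on the edges with both endpoints in $\Lambda$. So $\lambda_\Lambda$ satisfies (I3) at those edges, and we let $\Lambda\uparrow V$.
\end{proof}

When we condition on the shape of the cluster, (I3) holds only in the limit. We obtain it from a law of large numbers, in the spirit of \cite{AKN87} and of Madras' pattern theorem \cite{Mad99}.

\begin{lem}\label{lem:shape}
In the setting of item 3 of Theorem~\ref{thm:transitive}, mark the clusters belonging to $\mathcal A_n$ and let $Z_n=\p_{p_n}(K_o\in\mathcal A_n)$. Then \eqref{eq:escape} holds, and every limit $\mu$ in \eqref{eq:limit} is incipient.
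\end{lem}

\begin{proof}
Condition \eqref{eq:escape} holds by transitivity and because $k_n\to\infty$. Fix an edge $e$ with set of endpoints $\bar e$. The event $\{\bar e\lr\infty\}$ does not depend on $e$, so we may verify (I3) separately on this event and on its complement.

Let $\mathscr H_k$ be the cylinder event that at most $k$ vertices are connected to $\bar e$. When $k_n>k$, the event $\mathscr H_k\cap\sM(\Lambda)$ does not depend on $e$. Letting $n\to\infty$, and then $k\to\infty$ and $\Lambda\uparrow V$, proves (I3) on $\{\bar e\nlr\infty\}$.

To treat $\{\bar e\lr\infty\}$, let $N_e$ be the number of marked clusters touched by $e$. Conditioning on one of them shows that $\p_n(N_e=2)\leq Z_n\p_n(|K_o|\geq k_n)=o(Z_n)$. It therefore suffices to prove that
\begin{equation}\label{eq:shape}
\e_n\bigl[(\omega(e)-p_n)\one_{\sE}N_e\bigr]=o(Z_n)
\end{equation}
for every cylinder event $\sE$ that does not depend on $e$. For each edge $f$, let $\psi(f)$ be the number of distinct pairs $(\gamma e,\gamma\sE)$, with $\gamma\in\Aut(G)$, such that $\gamma e=f$ and $\gamma\sE$ occurs. This variable is bounded, depends only on edges within a bounded distance of $f$, and does not depend on $f$ itself. Let $S$ be the sum of $(\omega(f)-p_n)\psi(f)$ over all edges $f$ touching $K_o$. The mass-transport principle gives
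\[
\sum_{f\ni o}\e_n\bigl[(\omega(f)-p_n)\psi(f)N_f\bigr]=2\,\e_n\bigl[S/|K_o|\,;\,K_o\in\mathcal A_n\bigr].
\]
By invariance, the left side is a fixed positive multiple of the left side of \eqref{eq:shape}.

Colour the edges with finitely many colours so that $\psi(f)$ depends on no edge with the colour of $f$. For a given colour, condition on the edges of all other colours, and reveal one at a time the edges of the given colour that touch $K_o$. Their contribution to $S$ is a martingale with bounded increments, which takes $O(k)$ steps if $|K_o|=k$. The Azuma--Hoeffding inequality gives $\p_n(|K_o|=k,\,|S|\geq\delta k)\leq Ce^{-c\delta^2k}$ for every $\delta>0$. Since $S/|K_o|$ is bounded,
\[
\e_n\bigl[|S|/|K_o|\,;\,K_o\in\mathcal A_n\bigr]\leq\delta Z_n+C_\delta e^{-c\delta^2k_n}=(\delta+o(1))Z_n.
\]
As $\delta$ is arbitrary, this proves \eqref{eq:shape}.
\end{proof}

\subsection{Deduction of the main theorems from the uniqueness step}

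\begin{proof}[Proof of Theorem~\ref{thm:transitive} given Proposition~\ref{prop:unique}]
Let $(p_n,h_n)\to(p_c,0)$, mark the clusters meeting $\mathscr G_{h_n}$, and let $Z_n=\p_n(\sM(o))$. For each $k$ we have $\liminf Z_n/h_n\geq\e_{p_c}\min\{|K_o|,k\}$. Since $\e_{p_c}|K_o|=\infty$, this gives $h_n=o(Z_n)$, and \eqref{eq:escape} follows. By Lemma~\ref{lem:limit}, every subsequential limit is an $\Aut(G)$-invariant incipient measure giving mass $1$ to $\{o\lr\infty\}$. By Proposition~\ref{prop:unique} there is only one such measure. Call it $\mu_G$, and define
\[
\nu_G=\mu_G(\,\cdot\cap\{o\lr\infty\}).
\]
This proves item 1, and Lemma~\ref{lem:basic} gives the stated properties of $\nu_G$.

For fixed $p$, the limit of $\p_p(\,\cdot\mid o\lr\mathscr G_h)$ as $h\downarrow0$ is $\p_p(\,\cdot\mid o\lr\infty)$ if $p>p_c$ and is $\e_p[|K_o|;\,\cdot\,]/\e_p|K_o|$ if $p<p_c$. So item 2 follows from item 1.

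In item 3, every subsequential limit $\mu$ is invariant and, by Lemma~\ref{lem:shape}, incipient. It therefore equals $\mu_G$. Finally, the event $\{|K_o|\geq n\}$ can be certified by an exploration that finds fewer than $n$ open edges. Hence $\p_{p_c}(|K_o|\geq n)\geq(p_c/p)^n\p_p(o\lr\infty)$ for every $p>p_c$, and this probability is $e^{-o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Zd} given Proposition~\ref{prop:unique}]
Take $G=\Z^d$ and $\nu=\nu_G$. The limit of $n^{-1}\log\p_{p_c}(|K_o|=n)$ exists \cite{KS78}, \cite[Theorem 6.78]{Gri99}. It is zero because $K_o$ is finite and has infinite mean. Thus Theorem~\ref{thm:transitive} yields all of the limits except the first.

Let $H_n^1,\ldots,H_n^{2d}$ be the half-spaces $\{x:\pm x_j\geq n\}$, let $A_n$ be their union, and let
\[
Z_n=\p_{p_c}(o\lr A_n)=\p_{p_c}(o\lr\partial[-n,n]^d).
\]
With this common normalization, each of the targets $A_n,H_n^1,\ldots,H_n^{2d}$ satisfies \eqref{eq:escape}: the first bound follows from Harris' inequality, and the second probability vanishes for large $n$. Pass to a subsequence along which these targets yield incipient limits $\mu,\mu^1,\ldots,\mu^{2d}$.

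Fix $x\in\Z^d$ and $i$. The targets $H_n^i+x$ yield the translate of $\mu^i$ by $x$. One of $H_n^i$ and $H_n^i+x$ contains the other, in a way that does not depend on $n$, so $\mu^i$ is comparable with this translate. Proposition~\ref{prop:unique} with $\Gamma=\Z^d$ shows that $\mu^i$ is a multiple of $\mu_G$, and in particular is translation invariant. For each finite $\Lambda$, the events $\{\Lambda\lr H_n^i\}$ and $\{\Lambda\lr H_n^i+x\}$ are therefore nested and have probabilities differing by $o(Z_n)$. Taking the union over $i$, we obtain
\[
\p_{p_c}\bigl(\{\Lambda\lr A_n\}\,\triangle\,\{\Lambda\lr A_n+x\}\bigr)=o(Z_n).
\]
Hence $\mu$ is translation invariant. Since $\mu(o\lr\infty)=1$, Proposition~\ref{prop:unique} gives $\mu=\mu_G$. The subsequence was arbitrary, so the claim follows.
\end{proof}

\begin{rk}
Moving each half-space outwards by one step in this proof also gives the ratio limit theorem $Z_{n+1}/Z_n\to1$ for the critical one-arm probability.
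\end{rk}

\begin{proof}[Proof of Theorem~\ref{thm:local} given Proposition~\ref{prop:unique}]
Let $p_n=p_c(G_n)$, so that $p_n\to p_c(G)$ by \cite[Theorem 1.1]{EH23}. By Theorem~\ref{thm:transitive} and its proof, we can choose $h_n$ so small that $Z_n=\p_n(o\lr\mathscr G_{h_n})\geq nh_n$, and that $\p_n(\,\cdot\mid o\lr\mathscr G_{h_n})$ is within $1/n$ of $\nu_{G_n}$ in total variation on the ball of radius $n$. Lemma~\ref{lem:limit} yields an incipient subsequential limit $\mu$ on $G$ with $\mu(o\lr\infty)=1$. We must show that $\mu=\mu_G$.

Pass to a further subsequence such that each map from a finite subset of $V$ to $V$ extends to an automorphism of $G_n$ either for all large $n$ or for only finitely many $n$. Call maps of the first kind admissible, and let $\Gamma$ be the closed group of automorphisms of $G$ all of whose finite restrictions are admissible. By local finiteness and compactness, every admissible map extends to an element of $\Gamma$. So $\Gamma$ is transitive, and for any $x,y$ the orbit of $y$ under the stabilizer of $x$ is the same for $\Gamma$ as for $\Aut(G_n)$ when $n$ is large. A closed transitive group is unimodular exactly when the size of this orbit is symmetric in $x$ and $y$ \cite[Section 8.2]{LP16}. Hence $\Gamma$ is unimodular. By construction $\mu$ is $\Gamma$-invariant, and Proposition~\ref{prop:unique} gives $\mu=\mu_G$.
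\end{proof}

\section{Separating clusters via a four-point inequality}\label{sec:four}

We return to the general setting of Section~\ref{subsec:def}. The goal of this section is the following theorem.

\begin{thm}[Four-point inequality]\label{thm:four}
Let $\mu_1$ and $\mu_2$ be incipient, and write $u_i=u_{\mu_i}$. For all vertices $y$ and $z$,
\[
\int_{\{z\lr\infty\}}u_1(y;\cI)\,d\mu_2\ \geq\ u_1(y)u_2(z)-2\sqrt{u_1(y)u_2(z)u_1(z)u_2(y)}.
\]
\end{thm}

\begin{rk}
To deduce \eqref{eq:intro4}, attach infinite rays at $a$ and $b$. Let $\mu_1$ be the increasing limit as $k\to\infty$ of $p^{-k}$ times the law of percolation in which all but the first $k$ edges of the ray at $a$ are forced open. Then $\mu_1$ is incipient and $u_1(x)=\tau_{xa}$ on the original graph. Define $\mu_2$ in the same way using $b$.
\end{rk}

\subsection{Explorations and weighted pivotal edges}

The \textbf{exploration from $y$} grows a tree starting from the single vertex $y$. At each step it queries a previously unqueried edge with exactly one endpoint in the tree. It chooses one whose inner endpoint was reached earliest, breaking ties by a fixed rule. If the edge is open, it is added to the tree along with its outer endpoint. The exploration stops if no such edge remains. Every vertex of $K_y$ is reached, and every edge of $\partial K_y$ is queried, after finitely many steps.

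The \textbf{history} $\xi_t$ is the partial configuration revealed by the first $t$ steps. It stays constant once the exploration has stopped. If $m$ is $\p$ or an incipient measure and $m(\sE)<\infty$, then $m(\sE\mid\xi_t)$ is a $\p$-martingale. The \textbf{gap} of such a martingale at a given step is its value if the queried edge is open minus its value if the edge is closed. If two martingales have gaps $a$ and $b$, then the conditional expected increment of their product is $pq\,ab$.

Fix an incipient measure $\mu$ and write $u=u_\mu$. Let $A_t=\mu(y\lr\infty\mid\xi_t)$, and let $\alpha_e$ be the gap of $A$ at the step when $e$ is queried, with $\alpha_e=0$ if $e$ is never queried. If $e$ is queried after the history $\xi$ and has outer endpoint $v$, then
\[
\alpha_e=\mu(v\lr\infty,\,y\nlr\infty\mid\xi,\,e\text{ closed})\geq0.
\]
Note that $\alpha_e$ does not depend on the state of $e$.

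On the event $\{y\lr z\}$, let $\Piv(y,z)$ be the set of open edges whose closure disconnects $y$ from $z$. These edges lie on the tree path from $y$ to $z$, and we order them along that path. Define
\[
W_\mu(y,z)=u(y)+q\sum_{e\in\Piv(y,z)}\alpha_e .
\]
For $D\subseteq V$, let $\p^D$ be the law of percolation with all edges touching $D$ closed. The exploration and the weights $\alpha_e$ are the same functions of the configuration under $\p^D$ as under $\p$.

\begin{lem}[First moments]\label{lem:first}
For every set $D\subseteq V\setminus\{y\}$, finite or infinite, and every vertex $z$,
\begin{align}
u(y)-u(y;D)&\leq p\,\e^D\sum_{e\in\partial D}\alpha_e,\label{eq:loss}\\
\mu(y\lr z\off D,\ y\lr\infty\off D)&\leq\e^D\bigl[W_\mu(y,z);\,y\lr z\bigr].\label{eq:attach}
\end{align}
\end{lem}

\begin{proof}
Let $\tilde A_t=A_t+p\sum_e\alpha_e$, where the sum is over the edges of $\partial D$ queried by time $t$. When such an edge is found closed, $A$ drops by $p\alpha_e$. So $\tilde A$ is a $\p^D$-martingale with $\tilde A_t\geq A_t\geq0$ and $\tilde A_0=u(y)$.

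Now take $\omega$ according to $\mu$, and run the exploration on the configuration obtained from $\omega$ by closing all edges touching $D$. By \eqref{eq:product}, for each possible history $\xi$,
\begin{equation}\label{eq:history}
\mu\bigl(\text{the history $\xi$ arises, and $y\lr\infty$ in $\omega^\xi$}\bigr)=\p^D(\xi)\,\mu(y\lr\infty\mid\xi).
\end{equation}
Hence $\e^DA_t=\mu(\sE_t)$, where $\sE_t$ is the event that $y\lr\infty$ in $\omega$ after closing the edges of $\partial D$ queried by time $t$. These events decrease and have finite measure. On their intersection the exploration never stops, so $y\lr\infty$ off $D$. Thus $\lim_t\e^DA_t\leq u(y;D)$, and \eqref{eq:loss} follows from $\e^D\tilde A_t=u(y)$.

For \eqref{eq:attach}, let $\sigma$ be the time at which $z$ is reached and let $\tau_t=\p^D(y\lr z\mid\xi_t)$. By \eqref{eq:history} and optional stopping,
\[
\mu(\sigma\leq t,\ y\lr\infty\off D)\leq\e^D[A_\sigma;\sigma\leq t]\leq\e^D[\tilde A_t;\sigma\leq t]\leq\e^D[\tilde A_t\tau_t].
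\]
Neither $\tilde A$ nor $\tau$ changes when an edge of $\partial D$ is queried. At any other edge $e$, the gap of $\tau$ multiplied by $p$ is the conditional probability that $y\lr z$ and $e\in\Piv(y,z)$. Summing the expected increments of the product gives
\begin{equation}\label{eq:meanW}
\lim_{t\to\infty}\e^D[\tilde A_t\tau_t]=\e^D\bigl[W_\mu(y,z);\,y\lr z\bigr],
\end{equation}
which proves \eqref{eq:attach}.
\end{proof}

\begin{lem}[Second moment]\label{lem:second}
For all vertices $y$ and $z$,
\[
\e\bigl[W_\mu(y,z)^2;\,y\lr z\bigr]\leq2\,u(y)u(z).
\]
\end{lem}

\begin{proof}
Suppose that $f$ is queried after the history $\xi$ and has outer endpoint $w$. Set
\[
J_f=\mu(y\nlr w,\ w\lr z,\ w\lr\infty\mid\xi,\,f\text{ closed}).
\]
Write $\Piv=\Piv(y,z)$, with $\Piv=\emptyset$ if $y\nlr z$. The main step is to prove that
\begin{equation}\label{eq:future}
\e\Bigl[\one(f\in\Piv)\sum_{e\in\Piv,\ e\geq f}q\alpha_e\Bigm|\xi,\,f\text{ open}\Bigr]\leq J_f.
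\end{equation}

\medskip
\noindent\textbf{Proof of \eqref{eq:future}.} Continue the exploration from the history $(\xi,f\text{ open})$. For each subsequent history $\zeta$, let $\zeta^-$ be the same partial configuration with $f$ declared closed. Let $\sD=\{y\nlr w\}$, and consider the martingales
\[
U=\p(\sD\mid\zeta^-),\qquad X=\p(\sD,\,w\lr z\mid\zeta^-),\qquad Y=\mu(\sD,\,w\lr\infty\mid\zeta^-).
\]
The open edges of $\zeta^-$ form two disjoint finite trees, one containing $y$ and the other containing $w$. In particular $U>0$. Let $M=XY/U$. By \eqref{eq:C1},
\[
M\leq\mu(\sD,\,w\lr z,\,w\lr\infty\mid\zeta^-).
\]
The right side is a martingale starting at $J_f$, so $M$ has mean at most $J_f$ at all times. Initially $X=\p(f\in\Piv\mid\xi,f\text{ open})$ and $Y=\alpha_f$, so the initial value of $M$ is at least the term $e=f$ in \eqref{eq:future}. It remains to show that the expected increments of $M$ dominate the other terms.

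Let $e$ be the edge queried after $\zeta$, with outer endpoint $v$. Use the subscripts $0$ and $1$ for values after $e$ is found closed or open, and write $\p'$ and $\mu'$ for $\p$ and $\mu$ conditioned on $(\zeta^-,e\text{ closed})$. A direct calculation gives
\begin{equation}\label{eq:drift}
qM_0+pM_1-M=pq\,\frac{U_0U_1}{U}\Bigl(\frac{X_1}{U_1}-\frac{X_0}{U_0}\Bigr)\Bigl(\frac{Y_1}{U_1}-\frac{Y_0}{U_0}\Bigr).
\end{equation}

\emph{Case 1: the inner endpoint of $e$ is in the tree of $y$.} Then $e$ cannot be a pivotal edge following $f$. Opening $e$ replaces $\sD$ by $\sD\cap\{w\nlr v\}$, so that
\[
U_1=U_0-\p'(\sD,\,w\lr v),\qquad Y_1=Y_0-\mu'(\sD,\,w\lr v,\,w\lr\infty),
\]
and similarly for $X_1$. By \eqref{eq:C1}, both differences in \eqref{eq:drift} are non-positive. The expected increment of $M$ is therefore non-negative.

\emph{Case 2: the inner endpoint of $e$ is in the tree of $w$.} Now $U_1=U_0-\p'(\sD,\,y\lr v)$, and
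\begin{align*}
X_1&=X_0-\p'(\sD,\,y\lr v,\,w\lr z)+b,& b&:=\p'(\sD,\ v\lr z,\ y\nlr z,\ w\nlr z),\\
Y_1&=Y_0-\mu'(\sD,\,y\lr v,\,w\lr\infty)+a,& a&:=\mu'(\sD,\ v\lr\infty,\ y\nlr\infty,\ w\nlr\infty).
\end{align*}
By \eqref{eq:C2}, the two differences in \eqref{eq:drift} are at least $b/U_1$ and $a/U_1$ respectively. Since $f$ is open in the true history $\zeta$, we have $\alpha_e=\mu'(v\lr\infty,\,y\nlr\infty,\,w\nlr\infty)$. On this event, condition on $\cI$. By Lemma~\ref{lem:basic} the rest of the configuration is $\p'$-percolation with $\cI$ deleted, under which $\sD$ has probability at least $U_0$. Hence $a\geq U_0\alpha_e$. As $U,U_1\leq U_0$, we conclude that
\[
qM_0+pM_1-M\ \geq\ pq\,\frac{U_0^2}{UU_1}\,b\,\alpha_e\ \geq\ pb\cdot q\alpha_e.
\]
Here $pb$ is exactly the conditional probability given $\zeta$ that $f$ and $e$ both belong to $\Piv$. Summing over all steps proves \eqref{eq:future}.

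\medskip
\noindent\textbf{Summing over the first pivotal edge.} The martingale $B_t=\mu(z\lr\infty,\,y\nlr\infty\mid\xi_t)$ has gap $-J_f$ when $f$ is queried, by uniqueness of the infinite cluster. Since $\e[A_tB_t]\geq0$ for all $t$,
\begin{equation}\label{eq:budget}
pq\,\e\sum_{f\text{ queried}}\alpha_fJ_f\ \leq\ A_0B_0=u(y)\,\mu(z\lr\infty,\,y\nlr\infty).
\end{equation}
Next, take $D=\emptyset$ in \eqref{eq:meanW}. By \eqref{eq:Harris} we have $A_t\tau_t\leq\mu(y\lr z,\,y\lr\infty\mid\xi_t)$, and so
\begin{equation}\label{eq:meanupper}
\e\bigl[W_\mu(y,z);\,y\lr z\bigr]\leq\mu(z\lr\infty,\,y\lr\infty).
\end{equation}
Finally, on $\{y\lr z\}$, expanding the square gives
\[
W_\mu(y,z)^2\leq2u(y)W_\mu(y,z)+2\sum_{f\in\Piv}q\alpha_f\sum_{e\in\Piv,\ e\geq f}q\alpha_e.
\]
We bound the expectation of the first term by \eqref{eq:meanupper}, and that of the second by \eqref{eq:future} and \eqref{eq:budget}. The two bounds add up to $2u(y)u(z)$.
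\end{proof}

\subsection{Proof of the four-point inequality}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Write $W_i=W_{\mu_i}$, and let $\alpha_e$ denote the weights for the exploration from $y$ and the measure $\mu_1$. We claim that
\begin{equation}\label{eq:deficit}
\int_{\{z\in\cI\}}\bigl(u_1(y)-u_1(y;\cI)\bigr)\,d\mu_2\ \leq\ \e\bigl[W_1(y,z)\,W_2(z,y);\,y\lr z\bigr].
\end{equation}
The theorem follows from this claim, the Cauchy--Schwarz inequality and Lemma~\ref{lem:second}.

The part of the integral where $y\in\cI$ equals $u_1(y)\mu_2(z\lr y,\,z\lr\infty)$. By \eqref{eq:attach} with $D=\emptyset$, it is at most
\begin{equation}\label{eq:partone}
\e\bigl[u_1(y)\,W_2(z,y);\,y\lr z\bigr].
\end{equation}

For the part where $y\notin\cI$, apply \eqref{eq:loss} with $D=\cI$. By Lemma~\ref{lem:basic}, the exploration from $y$ has the same law under $\p^{\cI}$ as under $\mu_2$ conditioned on $\cI$. Writing $w_e$ for the outer endpoint of $e\in\partial K_y$, this part is therefore at most
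\[
p\int_{\{z\in\cI,\,y\notin\cI\}}\sum_{e\in\partial K_y}\alpha_e\one(w_e\in\cI)\,d\mu_2.
\]
Decompose according to the final history of the exploration from $y$. This history determines the weights $\alpha_e$ and the finite vertex set $D\not\ni z$ of $K_y$. By \eqref{eq:product}, its contribution is its $\p$-probability multiplied by
\[
p\sum_{e\in\partial D}\alpha_e\,\mu_2(z\lr w_e\off D,\ z\lr\infty\off D)\leq p\sum_{e\in\partial D}\alpha_e\,\e^D\bigl[W_2(z,w_e);\,z\lr w_e\bigr],
\]
where we used \eqref{eq:attach}. Under $\p$ conditioned on the same history, the cluster of $z$ and the exploration from $z$ are distributed as under $\p^D$. Summing over histories gives the upper bound
\[
p\,\e\Bigl[\sum_{e\in\partial K_y\cap\partial K_z}\alpha_e\,W_2(z,w_e);\ y\nlr z\Bigr].
\]

In each term of this sum, open the edge $e$. This gives a bijection onto the configurations with $y\lr z$ and $e\in\Piv(y,z)$, and multiplies probabilities by $p/q$. It does not change $\alpha_e$. Nor does it change $W_2(z,w_e)$: the set $\Piv(z,w_e)$ is unaffected because $e$ is a bridge, and the exploration from $z$ does not query $e$ before reaching $w_e$. In the new configuration $\Piv(z,w_e)\subseteq\Piv(z,y)$, so $W_2(z,w_e)\leq W_2(z,y)$. The last display is thus at most
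\[
\e\Bigl[q\sum_{e\in\Piv(y,z)}\alpha_e\,W_2(z,y);\ y\lr z\Bigr].
\]
Adding \eqref{eq:partone} proves \eqref{eq:deficit}.
\end{proof}

\section{Completing the proof: singularity and avoidance}\label{sec:proof}

We now prove Proposition~\ref{prop:unique}. Throughout this section $p=p_c$, and $\Delta$ is the degree of $G$. The claim is trivial if $\mu=0$, so we may assume that $\mu(o\lr\infty)=1$. Suppose for contradiction that $\mu\neq\mu_0$, and define
\[
\mu_+=(\mu-\mu_0)^+,\qquad\mu_-=(\mu_0-\mu)^+,\qquad u_\pm=u_{\mu_\pm}.
\]
These two measures are mutually singular, and are incipient by Lemma~\ref{lem:basic}. They give the same mass $\kappa$ to $\{o\lr\infty\}$, and $\kappa>0$ since they are not both zero. Note also that $\mu_-\leq\mu_0$.

\subsection{Singularity implies avoidance}

\begin{lem}\label{lem:avoid}
There is a vertex $v$ such that
\[
\int_{\{v\in\cI\}}\sum_{w\sim v}u_+(w;\cI)\,d\mu_->0.
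\]
\end{lem}

\begin{proof}
There is a partial configuration $\xi$ with
\begin{equation}\label{eq:sixteen}
\mu_+(o\lr\infty\mid\xi)>16\,\mu_-(o\lr\infty\mid\xi).
\end{equation}
Indeed, otherwise $\mu_+\leq16\mu_-$ on $\{o\lr\infty\}$, contradicting singularity.

We next check that $\xi$ has little effect on a distant vertex $z$. Let $\Lambda$ be the set of endpoints of the edges of $\xi$. Suppose that the states of these edges can affect whether $z\lr\infty$. Then, once they are all closed, $K_z$ is finite and meets $\Lambda$, while $\Lambda\lr\infty$ off $K_z$. Summing over the possibilities for $K_z$ and using \eqref{eq:product}, we get
\[
\bigl|\mu_\pm(z\lr\infty\mid\xi)-u_\pm(z)\bigr|\leq\p(z\lr\Lambda)\,\mu_\pm(\Lambda\lr\infty).
\]
The right side tends to $0$ as $z\to\infty$, since critical clusters are finite.

Choose $\gamma\in\Gamma$ that moves $o$ a long distance. Replacing $\gamma$ by its inverse if necessary, we may assume that $\gamma^{-1}\mu\leq\mu$. As $\mu_0$ is invariant, this gives $\gamma^{-1}\mu_+\leq\mu_+$ and $\gamma^{-1}\mu_-\geq\mu_-$. So $z=\gamma o$ satisfies $u_+(z)\leq\kappa\leq u_-(z)$, and if $z$ is far enough from $o$ then
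\[
\mu_+(z\lr\infty\mid\xi)\leq2\kappa\qquad\text{and}\qquad\mu_-(z\lr\infty\mid\xi)\geq\kappa/2.
\]
Together with \eqref{eq:sixteen}, this yields
\[
\mu_+(o\lr\infty\mid\xi)\,\mu_-(z\lr\infty\mid\xi)>4\,\mu_+(z\lr\infty\mid\xi)\,\mu_-(o\lr\infty\mid\xi).
\]
Apply Theorem~\ref{thm:four} with $y=o$, $\mu_1=\mu_+(\,\cdot\mid\xi)$ and $\mu_2=\mu_-(\,\cdot\mid\xi)$. The last display says that its right side is positive. Since $\mu_\pm(\,\cdot\mid\xi)\leq\mu_\pm/\p(\xi)$, it follows that $u_+(o;\cI)>0$ on a set of positive $\mu_-$-measure.

On this set $o\notin\cI$. Follow a path in $G$ from $o$ until it first enters $\cI$, say along an edge from $w$ to $v$. Then $u_+(w;\cI)>0$ by \eqref{eq:neighbour}. The lemma follows because there are only countably many choices of $v$.
\end{proof}

\subsection{Avoidance contradicts singularity}

We no longer need the equality $u_+(o)=u_-(o)$, so we move the root and assume that Lemma~\ref{lem:avoid} holds with $v=o$.

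\medskip
\noindent\textbf{Exposed vertices.} If $\gamma\in\Gamma$ fixes $o$, then $\gamma\mu$ and $\mu$ are comparable and give equal mass to $\{o\lr\infty\}$. Their difference is then an incipient measure vanishing on this event, so $\gamma\mu=\mu$. We may therefore define $\mu^x_\pm=\gamma\mu_\pm$ for each vertex $x$, where $\gamma$ is any element of $\Gamma$ with $\gamma o=x$. Write $x\preceq x'$ if $\mu_+^{x'}\leq\mu_+^x$. This relation is $\Gamma$-invariant, and by the hypothesis on $\mu$ any two vertices are comparable. Let $\varphi_x=d\mu_-^x/d\mu_0\in[0,1]$, and define the \textbf{exposure} of $x\in\cI$ by
\[
s(x)=\varphi_x\cdot\min\Bigl\{1,\ \sum_{w\sim x}u_{\mu_+^x}(w;\cI)\Bigr\}\in[0,1].
\]
By Lemma~\ref{lem:avoid}, the mean exposure $\rho=\int_{\{o\in\cI\}}s(o)\,d\mu_0$ is positive.

\medskip
\noindent\textbf{Finite pieces of the infinite cluster.} Let $\eps\in(0,1)$, and declare each edge \textbf{frozen} with probability $\eps$, independently of the other edges and of $\omega$. For $i\in\{0,+,-\}$, let $Q_i$ be the product of $\mu_i(\,\cdot\cap\{o\lr\infty\})$ with the law of the frozen set. Thus $Q_0$ is a probability measure and $Q_-=\varphi_oQ_0$. Let $C$ be the set of vertices joined to $o$ by paths of open, unfrozen edges, and let $F$ be the set of frozen edges in $\partial C$.

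The set $C$ is finite $Q_0$-almost surely. To see this, let $D$ be the set of vertices joined to $o$ by such paths inside the ball of radius $r$. If $C$ is infinite, then some vertex of $D$ at distance $r$ from $o$ has a neighbour connected to infinity off $D$. By \eqref{eq:product} and the fact that $u_{\mu_0}\equiv1$, this has probability at most $\Delta\sum_{x:\,d(o,x)=r}\p_{(1-\eps)p}(o\lr x)$, which tends to $0$ by Theorem~\ref{thm:inputs}.

The mass-transport principle now gives
\begin{equation}\label{eq:MTP}
\int g(o)\,dQ_0=\int\frac1{|C|}\sum_{x\in C}g(x)\,dQ_0
\end{equation}
for every non-negative $\Gamma$-equivariant function $g(x)$ of the configuration and the frozen set.

When $C$ is finite, we define the \textbf{piece} $\Sigma$ to consist of the set $C$, the list of frozen edges touching $C$, and the states of all edges touching $C$ other than those in $F$. There are countably many possible pieces. Define the \textbf{overlap}
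\[
O_\eps=\sum_\sigma\min\{Q_+(\Sigma=\sigma),\,Q_-(\Sigma=\sigma)\}.
\]
The next two lemmas contradict each other, and so complete the proof of Proposition~\ref{prop:unique}.

\begin{lem}
$O_\eps\to0$ as $\eps\downarrow0$.
\end{lem}

\begin{proof}
For a set of vertices $D$, let $\omega[D]$ be the set of open edges with both endpoints in $D$. By Lemma~\ref{lem:basic}, the conditional law of $\omega$ given $\omega[\cI]$ is the same under $Q_+$ and $Q_-$. Since $\mu_+$ and $\mu_-$ are singular, so are the two laws of $\omega[\cI]$. Given $\delta>0$, we can therefore find a cylinder event $\sE$ with
\[
Q_+(\omega[\cI]\in\sE)+Q_-(\omega[\cI]\notin\sE)<\delta.
\]
For each fixed $\omega$, a given vertex of $\cI$ belongs to $C$ with probability tending to $1$ as $\eps\downarrow0$. By dominated convergence, the same inequality holds with $\omega[C]$ in place of $\omega[\cI]$ when $\eps$ is small. Since $\Sigma$ determines $\omega[C]$, this gives $O_\eps<\delta$.
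\end{proof}

\begin{lem}
$O_\eps\geq p\rho^4/(12\Delta^2)$ for every $\eps\in(0,1)$.
\end{lem}

\begin{proof}
For $e\in\partial C$, let $w_e$ be its outer endpoint and let $r(e)=\min\{1,u_+(w_e;\cI)\}$. Note that $r(e)=0$ if $e$ is open, since then $w_e\in\cI$.

\medskip
\noindent\textbf{Comparing the weights of a piece.} Fix a possible piece $\sigma$. Let $\xi$ be the partial configuration it prescribes, and let $P(\sigma)$ be its probability when $\omega$ has law $\p$. Then
\[
Q_\pm(\Sigma=\sigma)=P(\sigma)L_\pm,\qquad\text{where }L_\pm=\mu_\pm(o\lr\infty\mid\xi).
\]
All edges of $\partial C\setminus F$ are closed in $\xi$. So $o\lr\infty$ requires that $w_e\lr\infty$ off $C$ for some $e\in F$, and since $\mu_-\leq\mu_0$ we have $L_-\leq|F|$.

To bound $L_+$ from below, let $K^e$ be the cluster of $o$ after closing $e$. For each $e\in F$, consider the event that $e$ is open, $K^e$ is finite, and $w_e\lr\infty$ off $K^e$. These events imply $o\lr\infty$. They are disjoint, because the event for $e$ provides an infinite path from $o$ that uses no other edge of $F$. Summing over the possibilities for $K^e$ and using \eqref{eq:product},
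\[
L_+\geq p\sum_{e\in F}\e\bigl[u_+(w_e;K^e)\mid\xi\bigr]\geq p\sum_{e\in F}\e\bigl[u_+(w_e;K_o)\mid\xi\bigr].
\]
Let $K_{o,n}$ be the cluster of $o$ inside the ball of radius $n$. Then $u_+(w_e;K_{o,n})$ is a decreasing function of finitely many edges. It is at least $u_+(w_e;K_o)$, and converges to it $\p$-almost surely. Applying \eqref{eq:Harris} to $\mu_-(\,\cdot\mid\xi)$ and letting $n\to\infty$ gives
\[
\e\bigl[u_+(w_e;K_o)\mid\xi\bigr]\geq Q_-\bigl[u_+(w_e;\cI)\bigm|\Sigma=\sigma\bigr]\geq Q_-\bigl[r(e)\bigm|\Sigma=\sigma\bigr]
\]
whenever $L_->0$, where $Q_-[\,\cdot\mid\cdot\,]$ denotes conditional expectation. Since $r(e)\leq1$ and $L_-\leq|F|$, we obtain
\[
\min\Bigl\{1,\frac{L_+}{L_-}\Bigr\}\geq p\,Q_-\Bigl[\frac1{|F|}\sum_{e\in F}r(e)\Bigm|\Sigma=\sigma\Bigr].
\]
Multiplying by $Q_-(\Sigma=\sigma)$ and summing over $\sigma$ yields
\begin{equation}\label{eq:overlap}
O_\eps\geq p\int\frac1{|F|}\sum_{e\in F}r(e)\,dQ_-.
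\end{equation}

\medskip
\noindent\textbf{Averaging over the frozen edges.} Let $N$ be the number of open edges in $\partial C$. These are all frozen, and $N\geq1$ because $C$ is finite and $o\lr\infty$. Given $\omega$ and $C$, the closed edges of $\partial C$ are frozen independently with probability $\eps$. By Jensen's inequality, for each such edge $e$ the conditional mean of $\one(e\in F)/|F|$ is at least $\eps/(1+N+\eps\Delta|C|)$. It follows from \eqref{eq:overlap} that
\begin{equation}\label{eq:TR}
O_\eps\geq p\int\frac TR\,dQ_-,\qquad\text{where}\quad T=\frac1{|C|}\sum_{e\in\partial C}r(e)\leq\Delta\quad\text{and}\quad R=\frac{2N}{\eps|C|}+\Delta.
\end{equation}

\medskip
\noindent\textbf{Mass transport.} Applying \eqref{eq:MTP} to the number of frozen edges at $x$ gives $\int N/|C|\,dQ_0\leq\eps\Delta$. Hence $\int R\,dQ_0\leq3\Delta$, and
\begin{equation}\label{eq:upperTR}
\int TR\,dQ_-\leq3\Delta^2.
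\end{equation}
Next, if $x'\in C$ and $o\preceq x'$, then $\mu_+\geq\mu_+^{x'}$, so the edges of $\partial C$ at $x'$ have total $r$-weight at least $s(x')$. Since $\varphi_o\geq s(o)$, a second application of \eqref{eq:MTP} gives
\[
\int T\,dQ_-\geq\int\frac{s(o)}{|C|}\sum_{\substack{x'\in C\\o\preceq x'}}s(x')\,dQ_0=\int\frac1{|C|^2}\sum_{\substack{x,x'\in C\\x\preceq x'}}s(x)s(x')\,dQ_0.
\]
Any two vertices are comparable, so the last integrand is at least $\frac12\bar s^{\,2}$, where $\bar s=|C|^{-1}\sum_{x\in C}s(x)$. By \eqref{eq:MTP} once more, $\int\bar s\,dQ_0=\rho$. Jensen's inequality therefore gives $\int T\,dQ_-\geq\rho^2/2$. Combining this with \eqref{eq:TR}, \eqref{eq:upperTR} and the Cauchy--Schwarz inequality,
\[
O_\eps\geq p\,\frac{\bigl(\int T\,dQ_-\bigr)^2}{\int TR\,dQ_-}\geq\frac{p\rho^4}{12\Delta^2}.\qedhere
\]
\end{proof}

\section{Closing discussion and open problems}\label{sec:closing}

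\noindent\textbf{General targets.} Some symmetry hypothesis is needed in Proposition~\ref{prop:unique}. On a regular tree, conditioning on a connection to vertices converging to a given end produces a different incipient measure for each end. The images of one such measure under the group fixing its end are scalar multiples of each other, so unimodularity of $\Gamma$ cannot be dropped either. On $\Z^d$ we expect no hypothesis to be necessary.

\begin{conj}
Every incipient measure for critical percolation on $\Z^d$, $d\geq2$, is translation invariant.
\end{conj}

By Lemma~\ref{lem:limit}, this would imply that $\p_{p_c}(\,\cdot\mid o\lr A_n)\to\nu$ for arbitrary non-empty sets $A_n$ receding to infinity. We have not proved this when $A_n$ is a single vertex. The limit as $p\uparrow p_c$ in Theorem~\ref{thm:Zd} is an averaged form of that statement.

\medskip
\noindent\textbf{Rates of convergence.} The four-point inequality is quantitative, but Section~\ref{sec:proof} argues by contradiction and gives no rate.

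\begin{problem}
Show that, for each cylinder event $\sE$ on $\Z^3$, the probability $\p_{p_c}(\sE\mid o\lr\partial[-n,n]^3)$ converges to $\nu(\sE)$ at a polynomial rate.
\end{problem}

\end{document}
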